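\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}
\numberwithin{equation}{section}

\newcommand{\Ric}{{\rm Ric}}
\newcommand{\Vol}{{\rm Vol}}
\newcommand{\II}{{\rm II}}
\newcommand{\rv}{{\rm v}}
\newcommand{\dR}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\NU}{\mathcal{NU}}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title[The Size of the Set of Nonunique Tangent Cones]{The Size of the Set of Nonunique Tangent Cones under Lower Ricci Curvature Bounds}
\author{Claude}
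\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a noncollapsed Gromov-Hausdorff limit of $n$-manifolds with Ricci curvature bounded below. Colding and Naber conjectured that the tangent cones of $X$ are unique outside a set of codimension three, and Cheeger, Jiang and Naber proved uniqueness outside a set of $(n-2)$-measure zero. We find the exact size of the exceptional set. It always has zero Hausdorff measure for the gauge $r^{n-2}\log(1/r)$. For every $n\geq 3$ and every gauge of larger order, there is a limit space in which it has infinite measure. In particular it can have dimension $n-2$, and the conjecture is false in all dimensions $n\geq 3$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the tangent cones of pointed Gromov-Hausdorff limits
\begin{align}\label{e:limit}
(M^n_j,g_j,p_j)\longrightarrow (X,d,p)\, ,\qquad \Ric_{M_j}\geq -(n-1)\, ,\qquad \Vol(B_1(p_j))>\rv>0\, .
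\end{align}
We write $\NU(X)$ for the set of points at which $X$ has two nonisometric tangent cones, and ask how large this set can be.

Cheeger and Colding \cite{ChC1}, \cite{ChC2} proved that all tangent cones of $X$ are metric cones, and that they are Euclidean outside a set of dimension $n-2$. Examples of nonuniqueness go back to Perelman \cite{Pe} and to \cite{ChC2}. Colding and Naber \cite{CoNa} showed that the tangent cones at one point can form a very general family. They conjectured that nevertheless
\begin{align}\label{e:conj}
\dim \NU(X)\leq n-3\, ,
\end{align}
see also \cite[Conjecture 2.7]{Na}. The stratification of \cite{ChC2} supports this: outside a set of dimension $n-3$, at least one tangent cone splits off $\dR^{n-2}$, and such a cone is determined by its volume density. Naber further conjectured that, for each $k\leq n-2$, \emph{every} tangent cone splits off $\dR^{k+1}$ outside a set of dimension $k$ \cite[Conjecture 2.16]{Na}. For positive results in the K\"ahler setting, due to Liu and Sz\'ekelyhidi \cite{LiSz}, we refer to the discussion in \cite{Na}.

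The best general result came from the analysis of neck regions. Jiang and Naber \cite{JiNa} developed this to prove the $L^2$ curvature bound under a two-sided Ricci bound. Their key idea is to control an error at each scale \emph{linearly} by the drop of a monotone quantity, averaged over a measure on the singular set, so that the errors can be summed over any number of scales. Cheeger, Jiang and Naber \cite{CJN} extended the analysis to \eqref{e:limit} and obtained
\begin{align}\label{e:CJN}
\cH^{n-2}\big(\NU(X)\big)=0\, .
\end{align}

We show that the idea of \cite{JiNa} improves \eqref{e:CJN} by one logarithm, and that nothing more is true.

\subsection{Main Result on Uniqueness}

A gauge is a continuous increasing function $h$ with $h(0)=0$, and $\cH^h$ is the associated Hausdorff measure. Let $\Theta(x)\in(0,1]$ be the volume density at $x$, and $S^m_\theta$ the round sphere of radius $\theta$. For small $r$ put
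\begin{align*}
h_0(r)=r^{n-2}\log(1/r)\, .
\end{align*}

\begin{theorem}[Uniqueness]\label{t:unique}
Let $X$ be as in \eqref{e:limit}, with $n\geq 3$. Then for $\cH^{h_0}$-a.e.\ $x\in X$, every tangent cone at $x$ is isometric to $\dR^{n-2}\times C(S^1_{\Theta(x)})$. In particular $\cH^{h_0}(\NU(X))=0$.
\end{theorem}

\subsection{Main Result on Nonuniqueness}

\begin{theorem}[Nonuniqueness]\label{t:example}
Let $n\geq 3$, and let $h$ be a gauge with $h(r)/h_0(r)\to\infty$ as $r\to0$. Then there are a limit $X$ as in \eqref{e:limit}, a number $\theta\in(0,1)$ and a compact set $\cK\subseteq X$ such that
\begin{enumerate}
\item $\cH^h(\cK)=\infty$;
\item at every point of $\cK$, both $\dR^{n-2}\times C(S^1_\theta)$ and $\dR^{n-3}\times C(S^2_{\sqrt\theta})$ are tangent cones.
\end{enumerate}
\end{theorem}

Taking $h(r)=r^{n-2}\log^2(1/r)$ gives the following.

\begin{corollary}
For each $n\geq3$ there is a limit as in \eqref{e:limit} with $\dim\NU(X)=n-2$. Thus \eqref{e:conj} is false, and so is the case $k=n-3$ of \cite[Conjecture 2.16]{Na}.
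\end{corollary}

\begin{remark}
The two cones in Theorem \ref{t:example} are homeomorphic. We do not address the separate conjecture \cite[Conjecture 2.9]{Na} on nonhomeomorphic tangent cones.
\end{remark}

\subsection{Outline of the Proofs}

This subsection is informal. Its purpose is to explain why the same logarithm appears in both theorems.

\subsubsection{Summing over Scales}
Suppose that $B_r$ contains many singular points whose volume ratios are almost constant. Then it carries a splitting map $u:B_r\to\dR^{n-2}$, and $r^{2-n}\int|\nabla^2u|^2$ is bounded by the average volume drop at scale $r$. Now let $B_{r_j}\subseteq B_r$ be much smaller balls which do not split. Unless $u$ degenerates on the way down, each of them holds about $r_j^{n-2}$ of this integral.

In codimension two this cost is scale invariant, so it is paid again at each of the $\log(1/r_j)$ scales above $r_j$. The total volume drop is bounded, which suggests $\sum h_0(r_j)\leq C$. The main difficulty is that $u$ may degenerate at scales where the singular set looks lower dimensional. We deal with this in Section \ref{s:unique}, by showing that it is exponentially unlikely to meet many such scales.

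The estimates of Section \ref{s:splitting} are variants of known ones. Lemma \ref{l:sharp} is an elliptic form of the sharp cone estimates of \cite{JiNa}, \cite{CJN}. Lemmas \ref{l:decay} and \ref{l:nondeg} correspond to the Hessian decay and nondegeneration results of \cite{CJN}. Proposition \ref{p:packing} follows the self-improvement argument of \cite{JiNa}, \cite{NaVa}. We prove them in the form we need.

\subsubsection{Constructing the Example}
We begin with an edge $\dR\times C(S^1_\theta)$ in dimension three. We round it off at a small scale $s$, and then pinch it again at isolated points spaced $\Lambda s$ apart. Each pinch is a cone over a smooth sphere. Inside it, the slow deformation of \cite{CoNa} takes the cross section to a round sphere and back, and at the bottom we cut a new edge. Iteration produces a Cantor set. Convex hypersurfaces were used by Li and Naber \cite{LiNa} to produce singular Cantor sets, and we use them for the rounding and the cutting.

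A row of pinches is not convex, and it has negative Ricci curvature along the edge. We correct this by stretching the metric in that direction with a superharmonic function. For a single pinch the correction decays like the Newton potential. For the whole row it behaves like $\Lambda^{-1}\log(1/\rho)$, where $\rho$ is the distance to the edge. To absorb its Hessian we must give up about $\Lambda^{-1}$ of cone angle at every scale between $s$ and $1$. The construction therefore works as soon as $\Lambda\gg\log(1/s)$.

\section{Background and Preliminaries}\label{s:background}

In Sections \ref{s:background}--\ref{s:unique} we fix $X$ as in \eqref{e:limit}, with the measure $\cH^n$, and put $k=n-2\geq1$. Theorem \ref{t:unique} is local, so we work at points of $B_1(p)$ and at small scales. Constants may depend on $n$ and $\rv$.

\subsection{Cones}\label{ss:cones}

We use the following facts from \cite{ChC1}, \cite{ChC2} about limits of rescalings $(X,r_i^{-1}d,x_i)$ with $r_i\to0$. Volumes of balls converge. If the volume ratio at a point of the limit is constant in the radius, then the limit is a metric cone with that point as a vertex. The set of all vertices of a cone is a Euclidean factor. Finally, a limit cone which splits off $\dR^{n-2}$ is $\dR^{n-2}\times C(S^1_\theta)$, where $\theta$ is its density.

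\subsection{The Bochner Measure}

The space $X$ is an ${\rm RCD}(-(n-1),n)$ space \cite{AGS}, \cite{EKS}. We use the Laplacian comparison and the local Poincar\'e and Sobolev inequalities. We also use the Cheng-Yau gradient estimate \cite{Ji}, Gaussian bounds for the heat kernel and its gradient \cite{JLZ}, and cutoff functions with bounded gradient and Laplacian \cite{MoNa}. Bounded harmonic functions on converging spaces subconverge locally uniformly and strongly in $W^{1,2}_{loc}$ \cite{AmHo}. An ${\rm RCD}(0,n)$ space with $k$ global harmonic functions whose gradients are orthonormal splits off $\dR^k$ \cite{ABS}.

If $f$ has constant Laplacian on an open set, the Bochner inequality \cite{EKS}, \cite{Gi} says that
\begin{align}\label{e:bochner}
\sigma_f\equiv\tfrac12\Delta|\nabla f|^2+\Big((n-1)|\nabla f|^2-\tfrac1n(\Delta f)^2\Big)\cH^n
\end{align}
is a nonnegative measure. For harmonic $f$ we have $\sigma_f\geq|\nabla^2f|^2\cH^n$. Since $\sigma_f$ is quadratic in $f$,
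\begin{align}\label{e:triangle}
\sigma_{f_1\pm f_2}\leq2\sigma_{f_1}+2\sigma_{f_2}\, .
\end{align}
For a harmonic map $u$ we sum over the components and set
\begin{align*}
\cE(u;x,r)=r^{-k}\sigma_u(B_r(x))\, .
\end{align*}
Testing \eqref{e:bochner} with a cutoff gives, for any constant $c\geq 0$,
\begin{align}\label{e:caccioppoli}
\cE(u;x,r)\leq C\fint_{B_{2r}(x)}\big||\nabla u|^2-c\big|+Ccr^2\, .
\end{align}

\begin{definition}
A harmonic map $u:B_r(x)\to\dR^k$ is an \emph{$\epsilon$-splitting} if $\fint_{B_r(x)}|\langle\nabla u_a,\nabla u_b\rangle-\delta_{ab}|\leq\epsilon$ for all $a,b$. The ball $B_r(x)$ is \emph{$\epsilon$-nonsplit} if, for all $\theta\in(0,1]$, its pointed Gromov-Hausdorff distance from the $r$-ball at a vertex of $\dR^k\times C(S^1_\theta)$ is at least $\epsilon r$.
\end{definition}

\subsection{Volume Drop and Pinched Sets}

By the Laplacian comparison,
\begin{align*}
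m_x\equiv\big(2n+(n-1)d_x^2\big)\cH^n-\Delta d_x^2
\end{align*}
is a nonnegative measure on $B_1(x)$. We define the \emph{drop} at $x$ and scale $r$ by
\begin{align*}
D(x,r)=r^{-n}m_x(B_{100r}(x))+r^2\, .
\end{align*}
If $\phi$ is smooth with compact support in $[0,\infty)$, integration by parts gives
\begin{align}\label{e:monotone}
t^{-n}\int\phi(d_x^2/t^2)\,dm_x=-2t\frac{d}{dt}\Big(t^{-n}\int\phi(d_x^2/t^2)\,d\cH^n\Big)+O(t^2)\, .
\end{align}
Hence $\int_0D(x,t)\,dt/t<\infty$ for every $x$. Note also that $D(x,r)\leq C\int_r^{2r}D(x,t)\,dt/t$.

\begin{definition}
A set $Z\subseteq B_1(p)$ is \emph{$(\gamma,\delta)$-pinched} if there is $r_0\leq10^{-3}$ such that
\begin{align*}
\Theta(x)\leq1-\gamma\, ,\qquad\int_0^{r_0}D(x,t)\frac{dt}{t}\leq\delta\qquad\text{for all }x\in Z\, .
\end{align*}
Whenever such a set is given, the radii we consider are at most $\delta r_0$.
\end{definition}

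For each $\delta$, the set $\{\Theta\leq1-\gamma\}\cap B_1(p)$ is a countable union of $(\gamma,\delta)$-pinched Borel sets. From \eqref{e:monotone} and Section \ref{ss:cones} we obtain the following compactness property.

\begin{quote}
$(*)$ Let $Z_i$ be $(\gamma,\delta_i)$-pinched with $\delta_i\to0$, and let $x_i\in Z_i$. Then any limit of $(X,r_i^{-1}d,x_i)$ is a cone of density at most $1-\gamma$. Every limit point of the $Z_i$ is a vertex, and the vertices form a Euclidean factor of dimension at most $k$.
\end{quote}

We call $x_0,\dots,x_k\in B_r(x)$ \emph{$\alpha$-independent} if the matrix
\begin{align*}
G_{ab}=\tfrac12\big(d(x_0,x_a)^2+d(x_0,x_b)^2-d(x_a,x_b)^2\big)\, ,\qquad1\leq a,b\leq k\, ,
\end{align*}
satisfies $G\geq\alpha^2r^2I$.

\begin{lemma}\label{l:soft}
Given $\gamma,\tau,\epsilon\in(0,1)$ there are $\alpha,\epsilon_1,\delta>0$ such that the following hold for every $(\gamma,\delta)$-pinched set $Z$ and $x\in Z$.
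\begin{enumerate}
\item A subset of $Z\cap B_r(x)$ either contains $\alpha$-independent points, or is covered by $C(n)\tau^{1-k}$ balls of radius $\tau r$.
\item If $u$ is an $\epsilon_1$-splitting on $B_r(x)$, then $B_r(x)$ is not $\epsilon$-nonsplit. Moreover $|u(x)-u(x')|\geq\frac12d(x,x')$ for all $x'\in Z$ with $r/50\leq d(x,x')\leq r/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Argue by contradiction with $\alpha,\epsilon_1,\delta\to0$, and use $(*)$. In (1) the limit set lies in a Euclidean space, and all of its $(k+1)$-tuples are affinely dependent. It therefore lies in a $(k-1)$-plane.

In (2) the limit map has orthonormal gradients near a vertex. Blowing it up there shows that the cone is $\dR^k\times C(S^1_\theta)$, with $\theta<1$. The limit map has zero Hessian by \eqref{e:bochner}, so it is the projection to $\dR^k$ followed by an isometry. This proves both assertions.
\end{proof}

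\subsection{Frostman Measures and Cubes}\label{ss:cubes}

We need two facts from measure theory. First, by Howroyd's theorem \cite{Ho}, a Borel set of positive $\cH^{h_0}$ measure contains a compact set which supports a nonzero finite measure $\nu$ with $\nu(B_r(x))\leq h_0(r)$ for all $x$ and all small $r$.

Second, let $Z\subseteq X$ be compact, $\tau\leq1/100$ and $t_i=\tau^it_0$. By \cite{KRS} there are nested Borel partitions of $Z$ into \emph{cubes}, such that a cube $Q$ of generation $i$ has a center $x_Q\in Q$ and
\begin{align}\label{e:cubes}
Z\cap B_{t_Q/10}(x_Q)\subseteq Q\subseteq B_{t_Q/2}(x_Q)\, ,\qquad t_Q\equiv t_i\, .
\end{align}
Disjoint cubes have disjoint balls $B_{t_Q/20}(x_Q)$.

\section{Splitting Functions on Pinched Sets}\label{s:splitting}

Throughout this section $Z$ is $(\gamma,\delta)$-pinched. We prove three estimates for splitting maps, and deduce from them the following.

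\begin{proposition}[Packing Estimate]\label{p:packing}
There is $A=A(\gamma)$ such that the following holds if $\delta\leq\delta(\gamma)$. Let $x\in Z$, and let $B_{r_j}(x_j)$ be disjoint balls with $x_j\in Z\cap B_r(x)$ and $r_j\leq r$. Then $\sum r_j^k\leq Ar^k$.
\end{proposition}

\subsection{Sharp Splitting}

\begin{lemma}\label{l:sharp}
Let $x\in Z$, and let $x_0,\dots,x_k\in Z\cap B_r(x)$ be $\alpha$-independent. If $\delta\leq\delta(\gamma,\alpha,\epsilon)$, then there is an $\epsilon$-splitting $v:B_{10r}(x)\to\dR^k$ with
\begin{align*}
\cE(v;x,4r)\leq C(\alpha)\sum_aD(x_a,r)\, .
\end{align*}
\end{lemma}
\begin{proof}
Rescale $r$ to $1$, and write $d_a=d_{x_a}$ and $D_a=D(x_a,r)$. Let $w_a\in W^{1,2}_0(B_{30}(x))$ be such that $f_a=d_a^2-w_a$ satisfies $\Delta f_a=2n$. The measure $\Delta w_a$ has total variation at most $CD_a$. Testing with truncations gives $\int_{|w_a|<t}|\nabla w_a|^2\leq CtD_a$ for all $t$. With the Sobolev inequality this yields, as in \cite{BoGa},
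\begin{align*}
\int_{B_{30}(x)}|w_a|+|\nabla w_a|\leq CD_a\, .
\end{align*}
On $B_{20}(x)$ the gradient estimate bounds $|\nabla f_a|$, and hence $|\nabla w_a|$. Since $|\nabla d_a^2|^2=4d_a^2$, it follows that $\int_{B_{20}(x)}\big||\nabla f_a|^2-4f_a\big|\leq CD_a$.

Now $\sigma_{f_a}$ equals $\frac12\Delta(|\nabla f_a|^2-4f_a)$ plus the curvature term of \eqref{e:bochner}, which after rescaling is $O(r^2)$. A cutoff gives $\sigma_{f_a}(B_4(x))\leq CD_a$. Put
\begin{align*}
v=\tfrac12G^{-1/2}(f_0-f_1,\dots,f_0-f_k)\, .
\end{align*}
This map is harmonic, and \eqref{e:triangle} gives the stated bound. As $\delta\to0$ we have $w_a\to0$. By $(*)$ the map $v$ then converges to orthonormal coordinates on the Euclidean factor, so it is an $\epsilon$-splitting for small $\delta$.
\end{proof}

\subsection{Decay and Nondegeneration}

\begin{lemma}\label{l:decay}
Let $\tau\leq\tau(\gamma)$ and $\delta\leq\delta(\gamma,\alpha,\tau)$, and let $x,x_0,\dots,x_k$ be as in Lemma \ref{l:sharp}. If $u$ is harmonic on $B_r(x)$ with $|\nabla u|\leq L$, then
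\begin{align*}
\cE(u;x,\tau r)\leq\tfrac12\cE(u;x,r)+C(\alpha,\tau)L^2\sum_aD(x_a,r)\, .
\end{align*}
\end{lemma}
\begin{proof}
We may take $r=1$ and $u$ scalar. Let $v$ be given by Lemma \ref{l:sharp}. Choose $T\in\dR^k$ so that the gradient of $\tilde u=u-T\cdot v$ is orthogonal in $L^2(B_{1/2}(x))$ to each $\nabla v_a$. Then $|T|\leq CL$. By \eqref{e:triangle} it is enough to show that
\begin{align*}
\cE(\tilde u;x,\tau)\leq\tfrac18\cE(\tilde u;x,1)\, .
\end{align*}

Suppose this fails along a sequence with $\delta\to0$, and normalize $\fint_{B_{1/2}}|\nabla\tilde u|^2=1$. By \eqref{e:caccioppoli} the left side is bounded, and so $\nabla^2\tilde u$ is bounded in $L^2(B_1)$. The Poincar\'e inequality for $|\nabla\tilde u|$ then bounds $\nabla\tilde u$ in $L^2(B_1)$. After subtracting constants, $\tilde u$ subconverges strongly on $B_{3/4}$ to a harmonic function on a ball in $\dR^k\times C(S^1_\theta)$, with $\theta\leq1-\gamma$.

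The expansion of the limit in homogeneous harmonic functions has no linear term. All other nonconstant terms have degree at least $\min\{2,\theta^{-1}\}\geq1+\gamma$. Hence
\begin{align*}
\lim\fint_{B_t}|\nabla\tilde u|^2\leq(2t)^{2\gamma}\qquad\text{for }t\leq\tfrac12\, .
\end{align*}
By \eqref{e:caccioppoli} we get $\limsup\cE(\tilde u;x,\tau)\leq C\tau^{2\gamma}$. On the other hand, choose $t=t(\gamma)$ with $(2t)^{2\gamma}=1/4$. Comparing the averages on $B_t$ and $B_{1/2}$ by the Poincar\'e inequality gives $\liminf\cE(\tilde u;x,1)\geq c(\gamma)$. This is a contradiction if $\tau\leq\tau(\gamma)$.
\end{proof}

\begin{lemma}\label{l:nondeg}
Let $u$ be an $\epsilon$-splitting on $B_{10r}(x')$, with $r\leq\epsilon\leq1$. Let $x\in B_r(x')$ and $s\leq r$. If $\int_s^r\cE(u;x,t)\,dt/t\leq\epsilon$, then $u$ is a $C\sqrt\epsilon$-splitting on $B_s(x)$.
\end{lemma}
\begin{proof}
Rescale $r$ to $1$. By \eqref{e:caccioppoli} the hypothesis extends up to radius $4$, with $C\epsilon$ in place of $\epsilon$. In particular $\cE(u;x,t)\leq C\epsilon$ for $s\leq t\leq2$.

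Let $f=\langle\nabla u_a,\nabla u_b\rangle-\delta_{ab}$. On $B_4(x)$ we have $|\Delta f|\leq C\sigma_u+C\epsilon^2\cH^n$ and $|\nabla f|\leq C|\nabla^2u|$. Let $p_t$ be the heat kernel at $x$, and $\phi$ a cutoff for $B_1(x)\subseteq B_2(x)$. Since $\int_{s^2}^1p_t\,dt\leq C(s+d_x)^{-k}$, integrating $\frac{d}{dt}\int\phi fp_t$ over $[s^2,1]$ gives
\begin{align*}
\Big|\int\phi fp_{s^2}\Big|\leq C\int_{B_2(x)}|f|+C\int_{B_2(x)}(s+d_x)^{-k}\,d|\Delta f|\leq C\epsilon\, .
\end{align*}
Let $\bar f$ be the mean of $f$ on $B_s(x)$. The Poincar\'e inequality gives $\fint_{B_t(x)}|f-\bar f|\leq C\sqrt\epsilon\,(1+\log(t/s))$ for $s\leq t\leq2$. By the Gaussian bounds, $\int\phi|f-\bar f|p_{s^2}\leq C\sqrt\epsilon$ and $\int\phi p_{s^2}\geq c$. Thus $|\bar f|\leq C\sqrt\epsilon$, and the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{p:packing}}

Fix $J$, and let $A'\leq J$ be the best constant for families of at most $J$ balls. We bound $A'$ independently of $J$, and may assume that it is large. Take such a family, rescale $r$ to $1$, and let $\mu=\sum r_j^k\delta_{x_j}$. Let $\eta<1/2$ be a constant fixed below, and let $t_i=\tau^i$ with $\tau=\tau(\gamma)$ from Lemma \ref{l:decay}. It suffices to prove
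\begin{align}\label{e:improve}
\mu(X)\leq\tfrac12A'+C(\gamma)\, ,
\end{align}
so we may assume that $\mu(X)>\eta A'$.

Call $B_t(x_j)$ \emph{heavy} if $t>r_j$ and $\mu(B_t(x_j))>\eta A't^k$. We claim that a subset with half of the mass of a heavy ball contains $\alpha$-independent points, where $\alpha=\alpha(\gamma,\eta)$. Otherwise Lemma \ref{l:soft} covers it by $C\kappa^{1-k}$ balls of radius $\kappa t$, with $\kappa$ as small as we wish. Each of these contains at most one center whose radius exceeds $2\kappa t$, and that radius is at most $t$. The subset therefore has mass at most
\begin{align*}
C\kappa^{1-k}\big(A'(2\kappa)^k+1\big)t^k\, .
\end{align*}
This is less than $\frac12\eta A't^k$ if $\kappa\ll\eta$ and $A'$ is large, which proves the claim. By Chebyshev's inequality, the independent points can be chosen with $D(\cdot,t)\leq2\fint_{B_t(x_j)}D(\cdot,t)\,d\mu$. The same argument applies to $B_1(x)$. Let $v:B_{10}(x)\to\dR^k$ be the resulting map of Lemma \ref{l:sharp}.

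Let $s_j$ be the largest $t_i$ for which $B_{t_i}(x_j)$ is not heavy. The doubling property of $X$ gives $\int_{B_t(z)}\mu(B_t(y))^{-1}d\mu(y)\leq C$. By Fubini,
\begin{align*}
\int\sum_i\Big(\fint_{B_{t_i}(y)}D(\cdot,t_i)\,d\mu\Big)d\mu(y)\leq C\delta\,\mu(X)\, .
\end{align*}
So the integrand is at most $C\delta$ on a set of centers with half of the total mass. For such a center $x_j$, summing Lemma \ref{l:decay} gives
\begin{align*}
\sum_{t_i\geq s_j}\cE(v;x_j,t_i)\leq C(\gamma,\eta)\delta\, .
\end{align*}
By Lemma \ref{l:nondeg}, if $\delta$ is small then $v$ is an $\epsilon_1$-splitting on $B_t(x_j)$ for all $t\in[s_j,9]$.

Among these centers choose a Vitali subfamily, so that the $B_{s_j/5}(x_j)$ are disjoint and the $B_{s_j}(x_j)$ cover. By Lemma \ref{l:soft}(2), the balls $B_{s_j/10}(v(x_j))\subseteq\dR^k$ are disjoint. Hence $\sum s_j^k\leq C$ over the subfamily. For each of its members, either $\mu(B_{s_j}(x_j))\leq\eta A's_j^k$, or $s_j\leq r_j$ and $\mu(B_{s_j}(x_j))=r_j^k\leq\tau^{-k}s_j^k$. Therefore
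\begin{align*}
\tfrac12\mu(X)\leq C(\eta A'+\tau^{-k})\, ,
\end{align*}
with $C$ independent of $\eta$. Choosing $\eta\leq1/(4C)$ proves \eqref{e:improve}. $\square$

\section{Proof of Theorem \ref{t:unique}}\label{s:unique}

Suppose the theorem fails. Points of density one have only Euclidean tangent cones. So there are $\gamma,\epsilon>0$ and a Borel set of positive $\cH^{h_0}$ measure on which $\Theta\leq1-\gamma$, and whose points are centers of arbitrarily small $\epsilon$-nonsplit balls.

Below we fix $\tau$ in terms of $\gamma$, and then $\delta$ in terms of $\gamma,\tau,\epsilon$. By Section \ref{ss:cubes}, our set contains a compact $(\gamma,\delta)$-pinched set $Z$ which is the support of a nonzero measure $\nu$ with
\begin{align}\label{e:frostman}
\nu(B_r(x))\leq h_0(r)\, .
\end{align}
Divide $Z$ into cubes with $t_0=\delta r_0/100$. By Proposition \ref{p:packing}, any disjoint subcubes $Q'$ of a cube $Q$ satisfy
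\begin{align}\label{e:cubepack}
\sum t_{Q'}^k\leq A_1t_Q^k\, ,
\end{align}
where $A_1\geq1$ does not depend on $\tau$. Put $D_Q=\fint_QD(\cdot,t_Q)\,d\nu$. The pinching gives
\begin{align}\label{e:sumdrop}
\sum_Q\nu(Q)D_Q<\infty\, .
\end{align}

\subsection{Thin and Thick Cubes}

The balls in Lemma \ref{l:soft}(1), with $r=t_Q$, meet at most $C_1\tau^{1-k}$ children of $Q$, where $C_1=C_1(n,\rv)$. Call $Q$ \emph{thin} if some collection of at most $C_1\tau^{1-k}$ children carries at least $\frac{63}{64}$ of its measure. For each thin cube we select one such collection. The other cubes are \emph{thick}.

By Chebyshev's inequality, a thick cube contains $\alpha$-independent points at which $D(\cdot,t_Q)\leq64D_Q$. Thus Lemmas \ref{l:sharp} and \ref{l:decay} apply on $B_{t_Q}(x)$ for every $x\in Q$, with $CD_Q$ in place of the sum of the drops.

\begin{lemma}\label{l:thin}
If $\tau\leq\tau(\gamma)$, there is $C$ with the following property. Let $m\geq1$ and let $Q$ have generation at most $4m$. Then the set of points which lie in at least $j$ thin cubes $Q'\subseteq Q$ of generation at most $4m$ has measure at most $Cm2^{-j}t_Q^k$.
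\end{lemma}
\begin{proof}
By \eqref{e:frostman}, a cube $Q'$ of generation at most $4m+1$ satisfies $\nu(Q')\leq Cm\,t_{Q'}^k$. Follow a point through its first $j$ thin subcubes of $Q$, and record each time whether it enters a selected child. There are $2^j$ possible records.

Suppose a record has at least $j/2$ unselected steps. Each of these has conditional probability at most $1/64$. So the points with this record have measure at most $8^{-j}\nu(Q)$.

Suppose instead that it has at least $j/2$ selected steps, and consider how $\sum t_{Q'}^k$ changes along it. By \eqref{e:cubepack}, passing to the next thin cubes multiplies this sum by at most $A_1$. Passing to the unselected children multiplies it by at most $A_1$, and passing to the selected children by at most $C_1\tau$. So the points with this record have measure at most $Cm\,A_1^{2j}(C_1\tau)^{j/2}t_Q^k$. Choose $\tau$ with $A_1^2(C_1\tau)^{1/2}\leq1/8$, and sum over the records.
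\end{proof}

From now on $\tau$ and $\delta$ are fixed, and constants may depend on everything except $m$, $j$ and the cubes.

\subsection{The Cost of Nonsplit Balls}

Apply \eqref{e:cubepack} to the maximal cubes with $\nu(Q)<c\,t_Q^k$. Their union has measure at most $Cc$. By \eqref{e:sumdrop} and Egorov's theorem, there are therefore $c>0$ and a set $Z'\subseteq Z$ of positive measure such that
\begin{enumerate}
\item[(a)] $\nu(Q)\geq c\,t_Q^k$ whenever $Q$ meets $Z'$;
\item[(b)] the series $\sum_{Q\ni x}D_Q$ converges uniformly on $Z'$.
\end{enumerate}
Let $E_m$ be the set of $x\in Z'$ such that $B_s(x)$ is $\epsilon$-nonsplit for some $s\in[t_{4m},t_{2m}]$. The following is the main estimate of this section.

\begin{lemma}\label{l:cost}
Let $m$ be large, and let $Q$ be a thick cube of generation $i\in[m,2m)$. Then
\begin{align*}
\nu(E_m\cap Q)\leq Cm\,t_Q^kD_Q\, .
\end{align*}
\end{lemma}
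\begin{proof}
Let $v$ be the splitting map of Lemma \ref{l:sharp} on $B_{10t_Q}(x_Q)$, so that
\begin{align}\label{e:mass}
\sigma_v(B_{4t_Q}(x_Q))\leq Ct_Q^kD_Q\, .
\end{align}
Let $x\in E_m\cap Q$. Write $Q_l$ for its cube of generation $l$, and $e_l=\cE(v;x,t_l)$. One of the balls $B_s(x)$ with $s\geq t_{4m}$ is $\epsilon$-nonsplit. So Lemmas \ref{l:soft}(2) and \ref{l:nondeg} imply
\begin{align*}
\sum_{l=i}^{4m}e_l\geq c_0>0\, .
\end{align*}
If $Q_l$ is thick, then $e_{l+1}\leq\frac12e_l+CD_{Q_l}$ by Lemma \ref{l:decay}. If it is thin, we use the trivial bound $e_{l+1}\leq\tau^{-k}e_l$. Since $e_i\leq CD_Q$, summation gives
\begin{align*}
c_0\leq C\sum_{l\geq i}D_{Q_l}+C\sum_{i\leq l\leq4m,\ Q_l\text{ thin}}e_l\, .
\end{align*}
By (b), the first term on the right is less than $c_0/2$ for large $m$. Number the thin cubes in the second sum by $j=1,2,\dots$, \emph{starting from the smallest}. For some $j$, the $j$th one has $e_l\geq c_1j^{-2}$.

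We have shown that for each $x\in E_m\cap Q$ there are $j\geq1$ and a cube $Q'\subseteq Q$ such that $x$ lies in at least $j$ thin subcubes of $Q'$ of generation at most $4m$, and
\begin{align}\label{e:heavy}
\sigma_v(B_{2t_{Q'}}(x_{Q'}))\geq c_1j^{-2}t_{Q'}^k\, .
\end{align}

Fix $j$, and let $\mathcal Q_j$ consist of the maximal cubes $Q'\subseteq Q$ of generation at most $4m$ which satisfy \eqref{e:heavy}. Select a disjoint Vitali subfamily of the balls in \eqref{e:heavy}. Each cube of $\mathcal Q_j$ lies in the fivefold enlargement of a selected ball of at least its own size. Applying Proposition \ref{p:packing} in these enlargements, and then \eqref{e:heavy} and \eqref{e:mass}, we get
\begin{align*}
\sum_{Q'\in\mathcal Q_j}t_{Q'}^k\leq Cj^2t_Q^kD_Q\, .
\end{align*}
Lemma \ref{l:thin} now gives $\nu(E_m\cap Q)\leq Cm\sum_jj^22^{-j}\,t_Q^kD_Q$.
\end{proof}

\subsection{Summing over Scales}

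By Lemma \ref{l:thin}, the points which lie in at least $m/2$ thin cubes of generations in $[m,2m)$ have measure at most $Cm2^{-m/2}$. Every other point of $E_m$ lies in at least $m/2$ thick cubes of these generations. We sum Lemma \ref{l:cost} over all such cubes, use (a), and divide by $m/2$. This cancels the factor $m$, which came from the logarithm in \eqref{e:frostman}, and leaves
\begin{align*}
\nu(E_m)\leq Cm2^{-m/2}+C\sum_{m\leq\,{\rm generation}(Q)<2m}\nu(Q)D_Q\, .
\end{align*}
By \eqref{e:sumdrop}, the sum of $\nu(E_m)$ over $m=2^l$ is finite. But every point of $Z'$ lies in infinitely many of these sets, and $\nu(Z')>0$. This contradicts the Borel-Cantelli lemma. $\square$

\section{Construction of the Building Block}\label{s:block}

We now work in dimension three, with coordinates $(x,y)\in\dR^2\times\dR$. The graph of a smooth convex function has nonnegative sectional curvature. The graph of $\lambda|x|$ is the edge $\dR\times C(S^1_{\theta(\lambda)})$, where $\theta(\lambda)=(1+\lambda^2)^{-1/2}$.

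For $0<\eta\leq1$, let $\cC(\lambda,\eta)$ be the graph of $\lambda\sqrt{|x|^2+\eta^2y^2}$. It is the cone over a strictly convex surface of revolution in $S^3$. This link is smooth and has Gauss curvature greater than $1$. Its area is continuous and strictly decreasing in $\lambda$, because the enclosed convex sets are nested. As $\eta\to0$ the area tends to $4\pi\theta(\lambda)$.

Fix a smooth convex function $\max_*$ on $\dR^2$ which is nondecreasing in both variables, and equals the maximum when its arguments differ by at least $1$.

\begin{definition}
A \emph{wedge of slope $\lambda$} is the graph of
\begin{align}\label{e:wedge}
{\max}_*\Big(\lambda_1\sqrt{|x|^2+\eta^2y^2}\, ,\ 10\lambda_1+2+\lambda|x|\Big)\, ,\qquad\lambda_1>\lambda>0\, ,
\end{align}
over a closed ball. The ball is so large that, near its boundary and outside it, the first argument exceeds the second by at least $2$.
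\end{definition}

A wedge is convex, and agrees with $\cC(\lambda_1,\eta)$ near its boundary. It is smooth except along a segment of the axis $\{x=0\}$, which we call its edge. On $\{|x|,|y|\leq5\}$ it is a piece of $\dR\times C(S^1_{\theta(\lambda)})$.

In the next statement $\Sigma$ is a surface of revolution, $\rho$ is the distance from its pole, and $K$ is its curvature. Let $q$ be the radial solution of $\Delta_\Sigma q=4$ which vanishes at the pole, and put $r^2=q+y^2$. The symbols $\nabla$ and $\Delta_0$ refer to the product metric on $\Sigma\times\dR$.

\begin{proposition}[Building Block]\label{p:block}
Let $0<\epsilon<\lambda$. There is a smooth radial convex function $F_\infty$ on $\dR^2$, with $sF_\infty(x/s)\to\lambda|x|$ smoothly away from $0$ as $s\to0$, whose graph $\Sigma$ satisfies $K\geq c(1+\rho)^{-9/4}$ and $q/\rho^2\to1$ at infinity. Moreover there is a space $\cB$ with the following properties.
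\begin{enumerate}
\item Outside a compact set, $\cB$ is $\Sigma\times\dR$ with the metric $e^{2w}g_\Sigma+e^{4w}dy^2$. Here $w\geq0$, $|\nabla^lw|\leq Cr^{-1-l}$ for $l\leq2$, and $-\Delta_0w\geq cr^{-13/4}$.
\item $\cB$ contains a scaled wedge of slope in $(\lambda-\epsilon,\lambda)$. Away from the edge of this wedge, $\cB$ is a smooth manifold with $\Ric\geq0$.
\item There are $t>0$ and a round sphere $S$, with area within $\epsilon$ of $4\pi\theta(\lambda)$, such that the ball of radius $t/\epsilon$ about any point of the wedge is $\epsilon t$-Gromov-Hausdorff close to the ball at the vertex of $C(S)$.
\end{enumerate}
\end{proposition}

\subsection{A Curvature Formula}

\begin{lemma}\label{l:ricci}
Let $g=e^{2w}g_\Sigma+e^{4w}a^2dy^2$ with $|w|,|a-1|\leq\frac12$, and let $N$ be the unit vector in the $y$ direction. Put
\begin{align*}
E=(|w|+|a-1|)|\nabla^2w|+|\nabla w|(|\nabla w|+|\nabla a|)\, .
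\end{align*}
Then for unit vectors $e$ tangent to $\Sigma$,
\begin{align*}
e^{2w}\Ric(N,N)&=-a^{-1}\Delta_\Sigma a-2\Delta_0w+O(E)\, ,\\
\Ric(N,e)&=O(|\nabla^2w|+E)\, ,\\
e^{2w}\Ric(e,e)&=K+O(|\nabla_\Sigma^2a|+|\nabla^2w|+E)\, .
\end{align*}
\end{lemma}
\begin{proof}
Let $f=e^{2w}a$. The slices $\{y={\rm const}\}$ have metric $g_y=e^{2w}g_\Sigma$, and are umbilic with principal curvature $\kappa=f^{-1}\partial_yw$. The Riccati, Codazzi and Gauss equations give
\begin{align*}
\Ric(N,N)&=-f^{-1}\Delta_{g_y}f-2N\kappa-2\kappa^2\, ,\qquad\Ric(N,e)=-e\kappa\, ,\\
\Ric(e,e)&=e^{-2w}(K-\Delta_\Sigma w)-f^{-1}\nabla^2_{g_y}f(e,e)-N\kappa-2\kappa^2\, .
\end{align*}
Expanding $f$ and $\kappa$ proves the lemma.
\end{proof}

Where $w$ is constant, the mixed term vanishes and no $y$-derivative of $a$ appears. This allows us to cut off $a$ in the $y$ direction at no cost.

\subsection{Pinching a Rounded Edge}

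\begin{lemma}\label{l:pinch}
Let $0<\lambda_0<\lambda$. There is $F_\infty$ as in Proposition \ref{p:block} such that, for all small $\eta$, there is a metric on $\dR^3$ with the following properties. It satisfies Proposition \ref{p:block}(1). Away from the origin it is smooth with $\Ric\geq0$. Near the origin it is isometric to a neighborhood of the vertex of $\cC(\lambda_0,\eta')$, where $\eta'/\eta\to1$ as $\eta\to0$.
\end{lemma}
\begin{proof}
In this proof the constants do not depend on $\eta$.

\emph{Step 1: A graph with convex slices.} Choose a smooth convex function $F_0$ on $[0,\infty)$ with $F_0(t)=\lambda_0t$ for $t\leq1$ and $F_0''>0$ for $t>1$. We require $F_0''=ct^{-5/4}$ for large $t$, and $F_0'\to\lambda$. Let $F_\infty(x)=F_0(\sqrt{|x|^2+25})$.

Then $K$ is comparable to $(1+\rho)^{-9/4}$, and $g_\Sigma=d\rho^2+b(\rho)^2d\varphi^2$ with $b'=\theta(\lambda)+O(\rho^{-1/4})$. Since $q'=4b^{-1}\int_0^\rho b$, we have for $r\geq1$
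\begin{align}\label{e:r}
\Delta_0r^2=6\, ,\qquad|\nabla r|^2=1+O(r^{-1/4})\, ,\qquad|\nabla^2r|\leq C/r\, .
\end{align}

Let $P_0(Y)$ be smooth, equal to $Y^2$ for $|Y|\leq4$, at least $16$ for $|Y|\geq4$, and equal to $25$ for $|Y|\geq5$. Let $\zeta$ be a cutoff which equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$. Define
\begin{align*}
\varrho^2=|x|^2+25+\zeta(|x|/R)\big(P_0(Y)-25\big)\, ,\qquad F(x,Y)=F_0(\varrho)\, .
\end{align*}
For $|x|$ comparable to $R$, the last term in $\varrho^2$ changes $D_x^2F$ by $O(R^{-3})$, while $D^2F_\infty\geq cR^{-5/4}$. We can therefore fix $R$ so large that $D_x^2F>0$ on $\{\varrho>1\}$.

On $\{\varrho\leq4\}$ we have $\varrho=|(x,Y)|$. Thus $F$ is convex there, and its full Hessian is positive definite where $\varrho>1$. Outside $\{|x|<2R,\ |Y|<5\}$ we have $F=F_\infty$.

\emph{Step 2: Correcting near the pinch.} Put $Y=\eta y$, and let $g_Y$ be the metric on the graph of $F(\cdot,Y)$. Consider the compact set
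\begin{align*}
\mathcal A=\{|x|\leq3R,\ |Y|\leq6,\ \varrho\geq2\}\, .
\end{align*}
Write the Ricci tensor of the graph of $F(x,\eta y)$ in the coordinates $(x,Y)$. As $\eta\to0$ the inverse metric tends to $g_Y^{-1}\oplus0$. By the Gauss equation, the Ricci tensor converges uniformly on $\mathcal A$ to
\begin{align*}
\mathcal R=({\rm tr}_{g_Y}\II)\,\II-\II\,g_Y^{-1}\,\II\, ,\qquad\II=(1+|D_xF|^2)^{-1/2}D^2F\, .
\end{align*}
On the $x$-plane this form is the Ricci tensor of $g_Y$, so it is positive there. Where $D^2F>0$ it is positive definite, as one sees by taking the third basis vector $\II$-orthogonal to the $x$-plane.

Hence there is a smooth rotation invariant function $\psi\geq0$, compactly supported in $\{\varrho>2,\ |Y|<7\}$, with $\mathcal R+\psi\,dY^2>0$ on $\mathcal A$. Let $\alpha(x,Y)$ be the radial solution of
\begin{align*}
-\Delta_{g_Y}\alpha=\psi\, ,\qquad\alpha(0,Y)=0\, .
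\end{align*}
It vanishes on $\{\varrho\leq2\}$ and on $\{|Y|\geq7\}$. For large $\rho$ we have $|\alpha|+|\partial_Y\alpha|\leq C\log\rho$ and $|\nabla^l_\Sigma\alpha|\leq C\rho^{-l}$ for $l=1,2$. Set
\begin{align*}
a=1+\eta^2\zeta(\eta\rho/20)\,\alpha(x,\eta y)\, .
\end{align*}

\emph{Step 3: The metric.} Let $U(t)=\exp(-(t-10)^{-1/4})$ for $t>10$, and $U(t)=0$ otherwise. Define
\begin{align*}
w=\int_r^\infty U(\eta t)\,t^{-2}\,dt\, ,\qquad g=e^{2w}\big(|dx|^2+dF^2\big)+e^{4w}a^2dy^2\, .
\end{align*}
On $\{r\leq10/\eta\}$ the function $w$ is a constant $w_0=O(\eta)$. There $g$ is a constant multiple of $|dx|^2+dF^2+a^2d\tilde y^2$, where $\tilde y=e^{w_0}y$ and $Y=\eta'\tilde y$ with $\eta'=e^{-w_0}\eta$. On $\{\varrho\leq2\}$ this is a convex graph, and on $\{\varrho\leq1\}$ it is $\cC(\lambda_0,\eta')$.

On $\mathcal A$, over unit intervals in $\tilde y$, the graph metric is $O(\eta)$-close in $C^2$ to a product $g_Y+d\tilde y^2$. The factor $a$ therefore changes its Ricci tensor by
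\begin{align*}
-\eta^2\big(\Delta_{g_Y}\alpha\,d\tilde y^2+\nabla^2_{g_Y}\alpha\big)+O(\eta^3)\, .
\end{align*}
In the coordinates $(x,Y)$ it follows that $\Ric_g\to\mathcal R+\psi\,dY^2$. So $\Ric_g>0$ on $\mathcal A$ for small $\eta$.

Everywhere else $F=F_\infty$, and Lemma \ref{l:ricci} applies. We have $|\nabla_\Sigma^2a|=o(K)$ as $\eta\to0$. Also $-\Delta_\Sigma a\geq0$, except on the region $\{20\leq\eta\rho\leq40,\ |Y|\leq7\}$, where it is $O(\eta^4\log(1/\eta))$. This proves $\Ric_g\geq0$ on all of $\{r\leq10/\eta\}$.

\emph{Step 4: The outer region.} For $r>10/\eta$ put $T=\eta U'(\eta r)r^{-2}$. Since $U'/U\geq\frac14t^{-5/4}$ and $tU'$ is bounded,
\begin{align*}
Ur^{-3}\leq4(\eta r)^{1/4}T\, ,\qquad T\leq Cr^{-3}\, .
\end{align*}
By \eqref{e:r},
\begin{align*}
-\Delta_0w=T|\nabla r|^2+3Ur^{-3}(1-|\nabla r|^2)=(1+o(1))T\, ,\qquad|\nabla^2w|\leq C(T+Ur^{-3})\, .
\end{align*}
Moreover $|w|+r|\nabla w|+|a-1|+r|\nabla a|\leq C/r$, so that $E=o(T)$. On the region where $a$ is cut off, $T\geq c\eta^3$ dominates the error from Step 3. Lemma \ref{l:ricci} now gives, for small $\eta$,
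\begin{align*}
\Ric(N,N)\geq T\, ,\qquad\Ric(e,e)\geq cr^{-9/4}\, ,\qquad|\Ric(N,e)|^2\leq CTr^{-3}(\eta r)^{1/4}\, .
\end{align*}
The last quantity is $o(Tr^{-9/4})$, so $\Ric_g>0$. For fixed $\eta$ and large $r$, the bounds on $w$ in Proposition \ref{p:block}(1) follow from the same formulas.
\end{proof}

\subsection{Slow Deformation of Cones}

The next lemma is a version of the construction in \cite{CoNa}, arranged to be exactly conical at both ends. We write $|S|$ for area.

\begin{lemma}\label{l:slow}
Let $S_0,S_1$ be smooth rotationally symmetric spheres of curvature greater than $1$. Suppose that $c^2=|S_1|/|S_0|>1$, and that $S_0$ has curvature greater than $c^2$. Then an arbitrarily small ball at the vertex of $C(S_0)$ can be replaced by a ball which is smooth with $\Ric\geq0$ away from one point, near which it is isometric to $C(S_1)$.
\end{lemma}
\begin{proof}
A rotationally symmetric sphere of area $4\pi l$ can be written as $\phi^{-1}dz^2+\phi\,d\varphi^2$ with $z\in[-l,l]$. Here $\phi$ is smooth and positive in the interior, $\phi(\pm l)=0$ and $\phi'(\pm l)=\mp2$. The curvature is $-\phi''/2$. Interpolating $\phi$ linearly gives a smooth path $g_t$ from $S_0$ to $S_1$ rescaled to the area of $S_0$. The path has constant area form and curvature greater than $c^2$.

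Let $\chi$ be smooth, equal to $c$ on $(-\infty,0]$ and to $1$ on $[3,\infty)$, with $\chi'<0$ on $(0,3)$. Let $\xi:\dR\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For large $L$ consider
\begin{align*}
dr^2+f(r)^2g_{\xi(L^{-1}\log r)}\, ,\qquad f(r)=\int_0^r\chi(L^{-1}\log t)\,dt\, .
\end{align*}
Where $\xi$ is locally constant, this is a warped product with $f''\leq0$ and $f'\leq c$, so $\Ric\geq0$. On the remaining interval the shape operator of the spheres is $f'/f$ plus a tracefree term of size $O(1/(Lr))$. Hence
\begin{align*}
r^2\Ric(\partial_r,\partial_r)=-2r^2f''/f+O(L^{-2})\geq c'L^{-1}\, ,
\end{align*}
while $r^2\Ric(\partial_r,e)=O(L^{-1})$ and $r^2\Ric(e,e)\geq c'$. So $\Ric>0$ there for large $L$. For small $r$ the metric is $C(S_1)$. For large $r$ we have $f=r+{\rm const}$, so it is the exterior of a ball in $C(S_0)$. Rescaling finishes the proof.
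\end{proof}

\subsection{Proof of Proposition \ref{p:block}}

Apply Lemma \ref{l:pinch} with $\lambda_0$ close to $\lambda$ and $\eta$ small. The link $S_0$ of $\cC(\lambda_0,\eta')$ then has area close to $4\pi\theta(\lambda)<4\pi$. Take $\lambda_1<\lambda_0$ very close to $\lambda_0$, and let $S_1$ be the link of $\cC(\lambda_1,\eta')$. Let $S$ be the round sphere of area $(|S_0||S_1|)^{1/2}$.

Lemma \ref{l:slow} applies first to $(S_0,S)$, and then at the new vertex to $(S,S_1)$. Replace a neighborhood of the last vertex by a scaled wedge \eqref{e:wedge}, of slope slightly less than $\lambda_1$. This gives (1) and (2). To obtain (3), make the second deformation at a scale much smaller than that of the exact cone $C(S)$ left by the first. $\square$

\section{Proof of Theorem \ref{t:example}}\label{s:example}

Let $\cB$ be a building block. We fix a large $r_1$, and call the complement of $\{r>r_1\}$ the \emph{core} of $\cB$. We take $r_1$ so large that the core contains the balls in Proposition \ref{p:block}(3). The following is the inductive step of the construction.

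\begin{proposition}[Inserting Blocks]\label{p:insert}
Let $W$ be a wedge of slope $\lambda$, and let $\cB$ be a building block for the same $\lambda$. Let $\Lambda=\Lambda(s)$ satisfy
\begin{align}\label{e:Lambda}
\Lambda/\log(1/s)\to\infty\text{ as }s\to0\, ,\qquad\Lambda\leq\log^2(1/s)\, .
\end{align}
For small $s$ there are spaces $W_s$, equal to $W$ near the boundary, with the following properties.
\begin{enumerate}
\item $W_s$ contains copies of the core of $\cB$ scaled by $s$, labelled by consecutive integers. Their number is comparable to $(\Lambda s)^{-1}$, and cores $j$ and $j'$ are at distance at least $c|j-j'|\Lambda s$. The constants here are absolute.
\item Away from the edges inside the cores, $W_s$ is smooth with $\Ric\geq-o(1)$.
\item $W_s\to W$ in the Gromov-Hausdorff sense, and the cores converge into the segment $\{x=0,\ |y|\leq1\}$.
\end{enumerate}
\end{proposition}

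\subsection{Proof of Proposition \ref{p:insert}}

We first work at the scale of $\cB$, on the range $|x|\leq C/s$.

\emph{Step 1: The background.} Let $C_1$ be a constant fixed in Step 2, and let $C_2$ be large in terms of $C_1$. Add to $F_\infty$ the radial function $G$ which vanishes for $|x|\leq10\Lambda$ and satisfies
\begin{align*}
G''(t)=\frac{C_2}{\Lambda t}\Big(1-\zeta\big(t/(10\Lambda)\big)\Big)\, .
\end{align*}
By \eqref{e:Lambda}, $G'\to0$ uniformly on our range. Let $\Sigma'$ be the graph of $F_\infty+G$. Let $\beta$ be the radial solution of
\begin{align*}
\Delta_{\Sigma'}\beta=C_1\Lambda^{-3}\zeta\big(\rho/(3\Lambda)\big)\, ,\qquad\beta(0)=0\, .
\end{align*}
Then $\beta=\frac14C_1\Lambda^{-3}q$ for $\rho\leq3\Lambda$, and on the whole range
\begin{align*}
0\leq\beta\leq CC_1\Lambda^{-1}\log(1/s)\to0\, ,\qquad|\nabla^2\beta|\leq CC_1\Lambda^{-1}(\Lambda+\rho)^{-2}\, .
\end{align*}
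The curvature of $\Sigma'$ is at least $c\Lambda^{-9/4}$ for $|x|\leq20\Lambda$, and at least $cC_2\Lambda^{-1}\rho^{-2}$ beyond. So it exceeds $|\nabla^2\beta|$ by as large a factor as we wish. By Lemma \ref{l:ricci}, the metric $g_{\Sigma'}+(1-\beta)^2dy^2$ has $\Ric\geq0$.

\emph{Step 2: Inserting one block.} On $\{r\geq2r_1\}$ use the metric of Lemma \ref{l:ricci} with $a=1-\beta$, and with $w$ replaced by $\tilde w=\zeta(r/\Lambda)w$. For $r\geq2\Lambda$ this is the background. For $2r_1\leq r\leq2\Lambda$ we have
\begin{align*}
-2\Delta_0\tilde w\geq cr^{-13/4}-C_0\Lambda^{-3}\, ,\qquad-a^{-1}\Delta_\Sigma a\geq C_1\Lambda^{-3}\, ,
\end{align*}
where $C_0$ depends only on $\cB$. Take $C_1=C_0$. On the same region $E\leq Cr^{-4}$ and $|\nabla^2\tilde w|+|\nabla^2a|\leq Cr^{-3}$. If $r_1$ was chosen large, then
\begin{align*}
\Ric(N,N)\geq cr^{-13/4}\, ,\qquad\Ric(e,e)\geq cr^{-9/4}\, ,\qquad|\Ric(N,e)|\leq Cr^{-3}\, ,
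\end{align*}
and hence $\Ric>0$. The same estimates show that $\cB$ itself has $\Ric>0$ on the fixed shell $\{r_1\leq r\leq2r_1\}$. There $\beta=O(\Lambda^{-3})$ in $C^2$. So we can cut off $\beta$ across this shell, and attach the core unchanged.

\emph{Step 3: Returning to the wedge.} In \eqref{e:wedge} replace $\lambda|x|$ by $s(F_\infty+G)(x/s)$. The new graph $W_s'$ is smooth and convex, and equals $W$ near the boundary. It converges to $W$ uniformly, and smoothly away from the axis. On $\{|x|,|y|\leq4\}$ it is the product of the rescaled $\Sigma'$ with an interval.

Regard $\beta$ as a function on this region, and let $\beta_*$ be its value at $|x|=4$. Let $\chi:\dR\to[0,1]$ equal $1$ on $[-2,2]$ and have support in $(-3,3)$. Replace $dy^2$ by $a^2dy^2$, where
\begin{align*}
a=1+\chi(|x|)\chi(y)\Big(\frac{1-\beta}{1-\beta_*}-1\Big)\geq1\, .
\end{align*}
For $|x|\leq2$ we have $\Ric\geq0$ as in Step 1, since the cutoff in $y$ costs nothing. For $|x|\geq2$ we have $a\to1$ smoothly, and so $\Ric\geq-o(1)$.

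On $\{|x|,|y|\leq2\}$, in the coordinate $y/(1-\beta_*)$, this metric is the rescaled background. Perform Step 2 at points of $\{x=0,\ |y|\leq1\}$ spaced $10\Lambda s$ apart. The modified regions are disjoint. This defines $W_s$ and proves (2).

\emph{Step 4: Distances.} Outside the cores, the metric of $W_s$ is at least that of $W_s'$, and in particular at least $dy^2$. Each core has extent $O(s)$ in $y$, which is much less than the spacing. This gives (1).

The regions of $W_s'$ replaced by the cores have total diameter $O(1/\Lambda)$. So a path in $W_s$ gives a path in $W_s'$ which is longer by at most $o(1)$. By lower semicontinuity of length in $\dR^4$, limits of distances in $W_s$ are at least the distances in $W$. Conversely, distances in $W$ are almost realized by paths which avoid the axis, and along these the metrics converge smoothly. Finally, a point in a core or with $|x|\leq t$ is within $Ct+o(1)$ of $\{|x|=t\}$. This proves (3). $\square$

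\subsection{The Limit Space}

Let $h$ be as in Theorem \ref{t:example}, and put $\omega(r)=\inf_{t\leq r}h(t)/h_0(t)$. Then $\omega(r)\to\infty$ as $r\to0$. The function
\begin{align*}
\Lambda(s)=\log(1/s)\,\min\big\{\omega(\sqrt s)^{1/2},\ \log(1/s)\big\}
\end{align*}
satisfies \eqref{e:Lambda}.

Let $X_0$ be the entire graph \eqref{e:wedge} with slope $2$. Suppose that $X_{i-1}$ has been built. Assume that it contains $N_{i-1}$ disjoint copies of one wedge, scaled by $l_{i-1}\leq1$, and that it is smooth with $\Ric\geq-1$ away from their edges. Choose a block for the slope of this wedge, with $\epsilon=2^{-i}$. Let $X_i$ be obtained by applying Proposition \ref{p:insert} in every wedge, with a parameter $s_i$. We choose $s_i$ last. We take it so small that $\Ric\geq-1$, and that distances change by at most $4^{-i}l_{i-1}$. We also require the new cores to have diameter at most $4^{-i}l_{i-1}$, and $l_i\leq l_{i-1}/4$.

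Each $X_i$ is a limit of complete smooth manifolds with $\Ric\geq-1$. Indeed, we can replace $|x|$ by $\sqrt{|x|^2+t^2}$ in the second argument of \eqref{e:wedge} for each of its wedges, and let $t\to0$. All of these spaces agree outside a set of bounded diameter. So the $X_i$ converge to a space $X$ which is a noncollapsed limit as in \eqref{e:limit}.

The nested cores converge to a Cantor set $\cK\subseteq X$. The slopes decrease to some $\lambda_\infty\geq1$, and we put $\theta=\theta(\lambda_\infty)<1$. Let $x\in\cK$. By Proposition \ref{p:block}(3), $C(S^2_{\sqrt\theta})$ is a tangent cone at $x$. By Proposition \ref{p:insert}(3), if each $s_{i+1}$ is small then the rescalings at $x$ by the radii $2^{-i}l_i$ converge to $\dR\times C(S^1_\theta)$.

\subsection{The Size of the Cantor Set}

Let $\nu$ be the probability measure on $\cK$ which gives mass $1/N_i$ to each core of generation $i$. Write $\Lambda_i=\Lambda(s_i)$ and $d_i=\Lambda_is_il_{i-1}$. Then $N_i/N_{i-1}$ is comparable to $l_{i-1}/d_i$. Also $l_i=\kappa_is_il_{i-1}$, where $\kappa_i$ depends only on the $i$th block.

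Let $d_{i+1}\leq r\leq d_i$. By Proposition \ref{p:insert}(1), a ball of radius $r$ meets at most $C$ cores of generation $i$, and at most $Cr/d_{i+1}$ cores of generation $i+1$. Hence
\begin{align*}
\nu(B_r(x))\leq\frac{Cr}{d_{i+1}N_{i+1}}\leq\frac{Cr}{l_iN_i}\leq\frac{C}{\kappa_il_{i-1}N_{i-1}}\,\Lambda_ir\equiv C_i\Lambda_ir\, ,
\end{align*}
and $C_i$ is fixed before $s_i$ is chosen. For small $s_i$ we have $r\leq\sqrt{s_i}$, and so
\begin{align*}
\Lambda_i\leq2\,\omega(\sqrt{s_i})^{-1/2}\,\omega(r)\log(1/r)\, .
\end{align*}
Our last requirement on $s_i$ is that $2C_i\,\omega(\sqrt{s_i})^{-1/2}\leq1/i$. Then
\begin{align*}
\sup_x\nu(B_r(x))=o\big(\omega(r)\,r\log(1/r)\big)\qquad\text{as }r\to0\, .
\end{align*}

Finally, consider $X\times\dR^{n-3}$, which is a limit as in \eqref{e:limit}. The compact set $\cK\times[0,1]^{n-3}$ carries the product of $\nu$ with Lebesgue measure, and this measure gives mass $o(h(r))$ to balls of radius $r$, uniformly. By the mass distribution principle the set has infinite $\cH^h$ measure. Each of its points has the two stated tangent cones. This proves Theorem \ref{t:example}. $\square$

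\end{document}
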